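# Mirror Principle without Convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the main theorem of *Mirror Principle II* to all projective manifolds and all vector bundles. We prove a genus zero mirror theorem for the zero locus of any transversal section, assuming neither convexity nor splitting. The hypergeometric series is formed from a presentation of the ambient manifold as a geometric invariant theory quotient. Among the consequences are a quantum Lefschetz theorem for divisors which are not nef, and the reduction conjecture of Iritani and Sanda.

## 1. Introduction

This paper takes up the problem of *Mirror Principle II* by Lian, Liu and Yau [21]. For the background, see [20][11].

Let $X$ be a projective manifold and $V$ a vector bundle on it. On the moduli space $M_{0,k}(d,X)$ of genus 0 stable maps, $V$ induces a virtual bundle $V_d$ with fiber $H^0(C,f^*V)-H^1(C,f^*V)$. There are two problems. The first is to compute
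$$K_d=\int_{[M_{0,0}(d,X)]^{vir}}b(V_d)$$
for a multiplicative class $b$. The second is to count rational curves in the zero locus $i:Y\to X$ of a transversal section of $V$. When $V$ is convex, the second problem is the case of the first in which $b$ is the Euler class. In general it is a different problem.

In [21] the $K_d$ are obtained from a hypergeometric series when $X$ is a convex balloon manifold with a linear sigma model, and the bundles are convex or concave with a splitting type. Lee [19] and Coates–Givental [8] removed the hypotheses on $X$. Quantum Riemann–Roch [8] determines the $K_d$ for every $V$, though not in hypergeometric form. For the second problem, quasimap theory [5][27][24] allows nonconvex bundles when $X$ is a quotient of a suitable affine variety. Wang [23] treats sums of semi-positive line bundles on orbifolds; on a manifold these are convex.

Here we prove a mirror theorem for both problems with no hypothesis on $X$ or $V$. Write $X=W/\!/G$, where $W$ is smooth and projective over an affine variety, in such a way that the section comes from an equivariant map $s$ from $W$ to a representation $R$. This is always possible, and $s^{-1}(0)$ may be singular away from the stable locus. From the equivariant invariants of $W$ we form a hypergeometric series $HG$. *Our main result, Theorem 6.1, is that $HG$ lies on the Givental cone of $Y$.* Theorem 7.2 is its counterpart for multiplicative classes. The mirror formula of [21] is the case $G=1$.

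For divisors we eliminate $W$ altogether (Theorem 7.4). For example, let $X$ be Fano with $J$-function $\sum J_dQ^d$, and let $Y$ be the intersection of smooth divisors $D_1,\dots,D_r$ with normal crossings. Then
$$\sum_d J_dQ^d\prod_{j=1}^r\frac{\prod_{c\le\langle D_j,d\rangle}(D_j+cz)}{\prod_{c<0}(D_j+cz)}$$
is the push-forward of a point on the cone of $Y$, whether or not the $D_j$ are nef. A mirror theorem for the *pair* $(X,D)$, with $D$ not nef, is due to You [26].

The case without a section has its own history. Toric and flag bundles are treated in [4][17][18][6]. For a torus acting on a projective $W$, the statement is the reduction conjecture of Iritani and Sanda [16, Conjecture 1.8]. It is proved in [16] for fixed divisors and in [14] for certain extremal $\mathbb C^*$-quotients. Woodward's localized adiabatic limit theorem [25] is an identity of the same kind for projective $W$, phrased in terms of the quantum Kirwan map, and González [12] relates that map to shift operators. For projective $W$ our theorem thus overlaps with their work, and we contribute an independent proof in the explicit form of [16]. In that setting $s$ is constant, so nonconvex zero loci do not arise.

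### 1.1. Main Ideas

*Step 1. The shift identity.* Each cocharacter $\beta$ of $G$ defines a bundle over $\mathbb P^1$ with fiber $W$. Its rotation invariant sections give a class $m_\beta$, which replaces $1/e(X_0/W_d)$ of [21]. This class is supported where $s$ has no component of negative weight. That is why the hypergeometric factor makes sense without convexity.

*Step 2. A fixed component.* Every triple $(X,V,s)$ has a presentation in which $Y$ is part of the fixed locus of $G$. There $HG$ is a discrete Fourier transform. A Wronskian identity converts it into a Gaussian integral, which preserves the cone by quantum Riemann–Roch.

*Step 3. Linking.* A manifold $W$ and its blow-up are two quotients of one $\mathbb C^*$-manifold. We apply Step 2 to both, $G$-equivariantly. It follows that the truth of the theorem is unaffected by blowing up unstable points.

*Step 4. Factorization.* After enlarging the group and compactifying, weak factorization joins any presentation to that of Step 2.

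The localization in Step 1 is the one used for shift operators [15]. Step 2 extends the rank one argument of [16], and uses ideas from [8][4][17] and the abelianization factor of [3]. The $\mathbb C^*$-manifold of Step 3 is that of [22][16].

## 2. Set-up

### 2.1. Conventions

Cohomology has complex coefficients, and $G$ is connected and reductive. A *$G$-manifold* is a connected smooth closed invariant subvariety $W\subset R_0\times\mathbb P(R_1)$, where $R_0,R_1$ are representations. Equivariant cohomology is completed by degree, so identities may be checked modulo classes of high degree.

A class is *pure* if it extends to a smooth projective equivariant compactification. By [9] these are the classes of lowest weight. Hence purity is independent of the compactification and is preserved by pull-back. Pure classes on an invariant open subset extend to pure classes.

A *degree* is an element of $\mathrm{Hom}(\mathrm{Pic}^G(W),\mathbb Z)$. For $L\in\mathrm{Pic}^G(W)_{\mathbb Q}$, let $\Lambda_L$ be the ring of series $\sum a_dQ^d$, over $d=0$ and $\langle L,d\rangle>0$, with finitely many terms below any bound on $\langle L,d\rangle$.

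An *input* is a finite sum $t(z)=\sum t_i\phi_iz^{k_i}$, where $k_i\ge0$, the $\phi_i$ are pure and homogeneous, and $t_i$ is a formal variable of the parity of $\phi_i$. Identities proved for such inputs extend by substitution to topologically nilpotent inputs over larger rings.

### 2.2. The cone

The evaluation maps of a $G$-manifold are proper. Summing over the stable range, put
$$F_W(t)=z+t(z)+\sum_{n,d}\frac{Q^d}{n!}\,ev_{0*}\left(\frac{\prod_{i=1}^nev_i^*t(-\psi_i)}{z-\psi_0}\cap[M_{0,n+1}(d,W)]^{vir}\right).$$
The *cone* $\mathcal L_W$ is the set of these series. It is defined by the *cone equation* $f=F_W(f_+-z)$, where $f_+$ is the part of $f$ polynomial in $z$. The cone *twisted* by $(V,b)$ is obtained by inserting $b(V_d)/ev_0^*b(V)$. We use three standard facts.

**(C1)** [8, §8][7, proof of Theorem 4.6]. Let $f$ be a family of points of the cone, with parameters $x$. Put $\partial_DQ^d=\langle D,d\rangle Q^d$ for a line bundle $D$. Let $\phi$ be a series in $z$, $x$, $z\partial_x$, the operators $c_1(D)+z\partial_D$ and $H^*(BG)$, whose coefficients are topologically nilpotent and tend to zero. Then $e^{\phi/z}f$ is a family of points of the cone.

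**(C2)** (Quantum Riemann–Roch [8][7].) Let $b(w)=e^{h(w)}$, with $h$ topologically nilpotent. Put
$$\log\Delta(w)=\sum_{m\ge0}\frac{B_m}{m!}(-z)^{m-1}h^{(m-1)}(w)=-\frac1z\int_0^wh-\frac12h(w)-\frac z{12}h'(w)+\cdots,$$
so that $\Delta(w-z)=b(w)\Delta(w)$. Multiplication by $\prod\Delta(\rho)$, over the Chern roots of $V$, carries the cone onto the twisted cone.

**(C3)** (Localization [13][4][10].) Let $A\subset G$ be a torus with centralizer $Z$, and let $C$ be a component of $W^A$ with normal bundle $N_C$. Write $H_Z^*(C)=H^*_{Z/A}(C)\otimes\mathbb C[\mathfrak a]$. In each degree of the first factor, the coefficients of $F_W(t)|_C$ are rational in $(\mathfrak a,z)$. Their poles lie on $z=0$ and on hyperplanes $\chi+cz=0$. Here $c$ is a positive integer, and $\chi$ is the tangent weight at $C$ of the normalization of a complete one-dimensional orbit closure. The expansion at $z=0$ lies on the cone of $C$ twisted by $N_C$ and the inverse equivariant Euler class.

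These facts are usually stated for projective $W$. In general, resolve the closure of $W$ in $\mathbb P(R_0\oplus\mathbb C)\times\mathbb P(R_1)$. The divisor at infinity is nef, and a connected curve of degree zero on it which meets $W$ lies in $W$. So the facts pass to $W$ by extending the inputs, discarding the other degrees, and restricting.

### 2.3. Models

**Definition 2.1.** *A model consists of a $G$-manifold $W$, an ample $L\in\mathrm{Pic}^G(W)$, a representation $R$ and an equivariant map $s:W\to R$, such that:*

1. *$G$ acts freely on the nonempty semistable locus $U$, and $X=U/G$ is projective;*
2. *$s$ is a submersion along $U_0=U\cap s^{-1}(0)$.*

Then $s$ gives a transversal section of $V=U\times_GR$, with zero locus $Y=U_0/G$. If $Y$ is disconnected, its components are treated separately. Equivariant line bundles descend to $X$, so curves in $Y$ have degrees, and $\mathcal L_Y$ is defined over $\Lambda_L$.

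*Example 1:* $G=1$, $W=X$ and $R=0$.

*Example 2:* $W=\mathbb C^N$ and $G$ is a torus, so that $X$ is toric.

*Example 3:* $W$ is a vector bundle over a projective manifold, with globally generated dual. This gives toric bundles and flag bundles, and $s$ is any equivariant fiberwise polynomial map satisfying condition 2.

In the next lemma $W$ may be singular.

**Lemma 2.2.** *Let $U\subset W$ satisfy condition 1. Then $U$ is still the semistable locus of an ample bundle if we replace $W$ by*

*(a) its blow-up along an invariant ideal which is trivial on $U$; or*

*(b) its closure in $R\times\mathbb P(R_0\oplus\mathbb C)\times\mathbb P(R_1)$, the first coordinate being $s$.*

Proof: Write $U$ as a finite union of sets $\{\sigma\ne0\}$, with $\sigma\in H^0(L^m)^G$. Let $n$ be large. In (a), let $E$ be the exceptional divisor. The $\sigma^n$ are sections of $(L^n(-E))^m$ vanishing on $E$. In (b), we may assume $L=\mathcal O_{\mathbb P(R_1)}(1)$. Let $D$ be the divisor at infinity. The $\sigma$ extend to sections of $(L(nD))^m$ vanishing on $D$.

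In both cases $U$ is the preimage of an open subset $X$ of the new quotient. That quotient is irreducible and $X$ is complete, so they are equal. $\square$

By (a), equivariant resolution of singularities also preserves condition 1.

**Lemma 2.3.** *Let $V,V'$ be bundles on a projective manifold $X$, and let $\varsigma$ be a transversal section of $V$ with zero locus $Y$. Let $R,R'$ be vector spaces of the same ranks, and put*
$$G=GL(R)\times GL(R'),\qquad N=\mathrm{Hom}(R,V)\oplus\mathrm{Hom}(R',V').$$
*There is a model in which $U\subset N$ is the set of isomorphisms, $s$ is proper and induces $\varsigma$, and $N|_Y$ is an open subset of $s^{-1}(0)$ along which $s$ is a submersion.*

Proof: Taking graphs, compactify $N$ to the fiber product $\bar N$ of Grassmann bundles of $R\oplus V$ and $R'\oplus V'$. The complement of $U$ is an invariant divisor $D$ which is ample over $X$. Twist $\mathcal O(D)$ by a sufficiently ample bundle from $X$. Then $U$ is a union of non-vanishing sets of invariant sections, so it is the semistable locus, as above. Put
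$$W^\circ=\{(v,x,\phi,\phi')\in R\times N:\ \phi(v)=\varsigma(x)\},\qquad s=v.$$
Where $v\neq0$ the equation is submersive in $\phi$, and where $v=0$ it is submersive in $x$. So $W^\circ$ is smooth, and $s$ is a submersion along $s^{-1}(0)=N|_Y$. The preimage of $U$ is a dense copy of $U$. Let $W$ be an equivariant resolution of the closure of $W^\circ$ in $R\times\bar N$. $\square$

We call this a *standard model*. In particular, every triple $(X,V,\varsigma)$ has a model.

## 3. The Shift Identity

*Notations:* For $k\in\mathbb Z$, put
$$[x]_k=\frac{\prod_{c\le k}(x+cz)}{\prod_{c\le0}(x+cz)}.$$
Let $\beta$ be a cocharacter of $G$. Let $Z_\beta$ be its centralizer, and $P_\beta$ the parabolic subgroup of nonnegative weights. If $\beta$ acts on the fibers of a bundle $N$, put $[N]_\beta=\prod[\nu]_{\nu(\beta)}$, over the equivariant Chern roots. For a representation $R=R^{\ge0}\oplus R^{<0}$, split by the weights of $\beta$, put
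$$\{R\}_\beta=[R]_\beta\,e(R^{<0}).$$
The factors with $c=0$ cancel, so this is an invertible class. Let $W_\beta^+$ be the set of $w$ for which $\lim_{c\to0}\beta(c)w$ exists. It is the preimage of $R_0^{\ge0}$, so it is closed and $P_\beta$-invariant. Note that $s(W_\beta^+)\subset R^{\ge0}$.

Consider the bundle over $\mathbb P^1$
$$E_\beta=\big(W\times(\mathbb C^2\setminus0)\big)/\mathbb C^*,\qquad(w,v)\sim(\beta(c)w,cv).$$
A second $\mathbb C^*$, with parameter $z$, acts by $(v_0,v_1)\mapsto(v_0,c^{-1}v_1)$. It acts trivially on the fiber over $\infty=[1:0]$, and through $\beta$ on the fiber over $0=[0:1]$. Equivariant classes and line bundles on $W$ induce ones on $E_\beta$. On the fiber over $0$ this is the substitution $\sigma_\beta:\chi\mapsto\chi+\chi(\beta)z$ of equivariant parameters.

Consider the $n$-pointed stable maps to $E_\beta$ of degree one over $\mathbb P^1$. Let $M_\beta$ be the part of the $\mathbb C^*$-fixed locus with no node or marked point over $\infty$. It is open and closed in the fixed locus. Its principal components are the sections $v\mapsto(\beta(v_0)w,v)$, with $w\in W_\beta^+$. For each $n$ and $d$ it is proper over $R_0^{\ge0}$. Hence $ev_\infty:M_\beta\to W_\beta^+$ is proper, and we put
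$$m_\beta(t)=z\sum_{n,d}\frac{Q^d}{n!}\,ev_{\infty*}\left(\frac{\prod_iev_i^*t(-\psi_i)}{e(N^{vir})}\cap[M_\beta]^{vir}\right).$$
Its coefficients lie in the Borel–Moore homology of $W_\beta^+$, equivariant for $Z_\beta$, or equivalently for $P_\beta$. Note that $m_0=F_W$. We restrict such a class to a submanifold of $W$ by first pushing it forward to $W$.

**Lemma 3.1.** *A class in $H^{BM}_{Z_\beta}(W^+_\beta)$ is determined by its restriction to $W^\beta$.*

Proof: Filter $W^+_\beta$ by closed subsets $W_j$ whose differences are the attracting cells of the components $C_j$ of $W^\beta$. Given $m\ne0$, let $j$ be least such that $m$ comes from a class on $W_j$. This class is nonzero on the cell $W_j\setminus W_{j-1}$, so it gives a nonzero element of $H^*_{Z_\beta}(C_j)$. Now $m|_{C_j}$ is that element times $e(N_{C_j}^{<0})$, which is not a zero divisor. $\square$

Let $d(C,\beta)$ be the degree which assigns to a line bundle the weight of $\beta$ on it along $C$.

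**Lemma 3.2.** *Let $A$ be a torus containing $\beta$, and $C$ a component of $W^A$. Then*
$$m_\beta(t)|_C=Q^{d(C,\beta)}\,\frac{\sigma_\beta\big(F_W(t)|_C\big)}{[N_C]_\beta}.\tag{3.1}$$

Proof: Localize with respect to $A$ [13]. A fixed point of $M_\beta$ over $C$ consists of a constant section, together with an $A$-fixed stable map to the fiber over $0$, attached at its marked point $x_0$. So the same fixed loci, with the same virtual classes, compute $m_\beta|_C/e(N_C)$ and $F_W|_C/e(N_C)$. The parameters differ by $\sigma_\beta$, and the degrees by $d(C,\beta)$.

By the normalization sequence, the first virtual normal bundle has three more terms. Moving the node contributes $z$, and smoothing it contributes $z-\psi_0$. The index of $N_C(-0)$ along the section contributes $e(N_C)[N_C]_\beta/\sigma_\beta e(N_C)$. Dividing by these gives (3.1). The two cases without a bubble give the terms $z$ and $t(z)$. $\square$

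We call (3.1) the *shift identity*.

**Lemma 3.3.** *Only finitely many pairs $(\beta,d)$, with $\beta$ up to conjugacy and $\langle L,d\rangle$ bounded, occur in the $m_\beta|_U$. They satisfy $\langle L,d\rangle>0$ unless $\beta=0$ and $d=0$.*

Proof: Let $w\in U$ have its limit in $C$. A point of $M_\beta$ over $w$ has degree $d(C,\beta)$ plus that of an effective curve in $W$. So it suffices to show that $\langle L,d(C,\beta)\rangle\ge\eta|\beta|$ for a fixed $\eta>0$.

An invariant section which is nonzero at $w$ shows that this number is nonnegative. If it is zero, the section is nonzero at the limit. The limit then lies in $U$ and is fixed by $\beta$, so $\beta=0$. For $\beta$ in a maximal torus, the number is a rational piecewise linear function on a rational cone. The function and the cone depend only on which weights occur in the coordinates of $w$. There are finitely many possibilities, and the bound follows. $\square$

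Let $0^!$ be the refined Gysin map of $0\in R^{\ge0}$, taken along $s:W^+_\beta\to R^{\ge0}$. Let $\pi_\beta:(U_0\cap W_\beta^+)/P_\beta\to Y$ be the projection. It is proper.

**Definition 3.4.** *The hypergeometric series of a model is the sum, over conjugacy classes of cocharacters,*
$$HG(t)=\sum_\beta\pi_{\beta*}\Big(\{\mathfrak g\}_\beta\,\{R\}_\beta\;0^!m_\beta(t)\big|_{U_0}\Big).\tag{3.2}$$
*We say that the mirror principle holds for the model if $HG(t)\in\mathcal L_Y$ for every input $t$.*

In Example 2 we have $m_\beta(0)=zQ^\beta/\prod_a[D_a]_{\langle D_a,\beta\rangle}$, where the $D_a$ are the toric divisors. So (3.2) is then the usual toric series.

**Remark 3.5.** *Projectivity of $X$ was not used in this section. If a second group $K$ acts on the data and commutes with $G$, everything can be done $K\times G$-equivariantly, with $\beta$ still running over the cocharacters of $G$.*

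## 4. Fourier Transforms

### 4.1. An algebraic identity

Let $H$ be an algebra with central nilpotent elements $c_1,\dots,c_r$, and write
$$p(\lambda)=\lambda^r+c_1\lambda^{r-1}+\dots+c_r=\prod_\rho(\lambda+\rho).$$
Let $\mathcal M$ be the module of fractions $g(\lambda)/\prod_{c=1}^np(\lambda+cz)$, with $g\in H[z^{\pm1},\lambda]$ and $n\ge0$. The operator
$$\mathcal Sf=p(\lambda)f(\lambda-z)$$
is invertible on $\mathcal M$. Since $p$ is monic, $\mathcal M$ is free over $H[z^{\pm1},\mathcal S^{\pm1}]$, with basis $1,\lambda,\dots,\lambda^{r-1}$.

The *discrete transform* is $\mathcal Df=\sum_{k\in\mathbb Z}S^k(\mathcal S^{-k}f\bmod p)$. It is a Laurent series in a variable $S$, and
$$\mathcal D\mathcal Sf=S\,\mathcal Df,\qquad\mathcal D(\lambda f)=(\lambda+zS\partial_S)\mathcal Df.\tag{4.1}$$

Next let $a^r=S$, $\delta=a^{-1/2}$ and $\lambda=a+x/\delta$. Let $\Delta_a$ be the series of (C2) for $b(w)=(1+w/a)^{-1}$. Then
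$$\Gamma(\lambda):=\prod_\rho\Delta_a(\rho+\lambda-a)^{-1}=e^{-rx^2/2z}\,\Gamma_1,\qquad\Gamma_1\in1+\delta H[x,z^{\pm1}][[\delta]].$$
The *continuous transform* is the normalized formal Gaussian integral of $\Gamma f\,dx$:
$$\mathcal F_af=\exp\Big(\frac z{2r}\partial_x^2\Big)(\Gamma_1f)\Big|_{x=0}.$$
It satisfies
$$\mathcal F_a\mathcal Sf=S\,\mathcal F_af,\qquad a\partial_a\mathcal F_af=\frac rz\mathcal F_a(\lambda f)+\Big(\frac{c_1-ra}z+\frac{r-1}2\Big)\mathcal F_af.\tag{4.2}$$
Indeed, the formal integral kills derivatives, so it is invariant under $\lambda\mapsto\lambda-z$. The first equation then follows from $\Gamma(\lambda-z)=\Gamma(\lambda)p(\lambda)/S$. For the second, differentiate at fixed $\lambda$. Only the first two terms of $\log\Delta_a$ depend on $a$, and they give $a\partial_a\log\Gamma=(r\lambda+c_1-ra)/z+r/2$. The measure $dx=\delta\,d\lambda$ contributes $-1/2$.

Let $a_1,\dots,a_r$ be the $r$-th roots of $S$. Put $\mathsf v=\prod_{i<j}(\lambda_j-\lambda_i)$. Let $\epsilon=1$ if $r=1$, and $\epsilon=0$ otherwise.

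**Lemma 4.1.** *For each symmetric $f\in\mathcal M^{\otimes r}$ there is a Laurent polynomial $\Phi(f)\in H[z^{\pm1},S^{\pm1}]$ such that*
$$\mathcal D^{\otimes r}(\mathsf vf)=e^{\epsilon S/z}\,\Phi(f)\,\mathsf v,\qquad(\mathcal F_{a_1}\otimes\dots\otimes\mathcal F_{a_r})(\mathsf vf)=\Phi(f)\,\mathsf v(a_1,\dots,a_r).$$

Proof: Both transforms factor through the tensor power of $\mathcal M$ over $H[z^{\pm1},\mathcal S^{\pm1}]$. Its antisymmetric part is free of rank one, generated by $\mathsf v$. Define $\Phi(f)$ by writing $\mathsf vf=\Phi(f)\mathsf v$ there. It remains to treat $f=1$, where the left sides are Wronskians.

The matrix expressing $\lambda,\dots,\lambda^r$ in the basis of $\mathcal M$ has trace $-c_1+\epsilon\mathcal S$. Multiplication by $\lambda$ modulo $p$ has trace $-c_1$. By (4.1) and Liouville's formula, the first Wronskian $w$ satisfies $zS\partial_Sw=\epsilon Sw$. Its value at $S=0$ is $\mathsf v$.

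Likewise, by (4.2) and $\sum a_i=\epsilon S$, the second satisfies $rS\partial_Sw=\binom r2w$. It therefore equals its leading term $\mathsf v(a_1,\dots,a_r)$. $\square$

### 4.2. The case of a fixed component

We work in the setting of Remark 3.5. Let $G=\prod_jGL(R_j)$, with maximal torus $T$. Let $B$ be a $K$-manifold with equivariant bundles $V_j$ of rank $\dim R_j$. Put $N=\bigoplus\mathrm{Hom}(R_j,V_j)$.

**Proposition 4.2.** *Suppose that $N$ is an invariant open subset of $s^{-1}(0)$ along which $s$ is a submersion. Suppose that its zero section is a component of $W^T$, and that $U_0\cap N$ is the set of isomorphisms, with quotient $B$. Then $HG(t)$ lies on the $K$-equivariant cone of $B$.*

Proof: We write the proof for one factor $GL_r$. With several factors, one treats each group of variables in the same way, with its own $S$ and $\delta$.

Let $H$ be the pure part of $H^*_K(B)$, and let $c_i=c_i(V_1)$. Write $N=\bigoplus_iV_1\otimes\lambda_i$ under $T$. Put $f=F_W(t)|_B$. It is symmetric in the $\lambda_i$. Since $G$ fixes $B$, we have $Q^{d(B,\beta)}=q^{\beta_1+\dots+\beta_r}$ for a monomial $q$. By the proof of Lemma 3.3, applied to $\beta=(1,\dots,1)$, $q$ has positive degree.

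The normal bundle of $B$ is $N\oplus R$, and $m_\beta|_B=e(R^{<0})\,(0^!m_\beta)|_B$. So the shift identity gives
$$\{R\}_\beta\,(0^!m_\beta)|_B=q^{\beta_1+\dots+\beta_r}\,\mathcal S^{-\beta}f.\tag{4.3}$$
In particular, every $\mathcal S^{-\beta}f$ is regular at $\lambda=0$.

First we show that the coefficients of $f$ lie in $\mathcal M^{\otimes r}$. A complete curve meeting $B$ lies in $s^{-1}(0)$, and a one-dimensional $T$-orbit in $N$ lies in a single summand. By (C3), a given coefficient has poles only on $z=0$ and on hyperplanes $\lambda_i+cz=0$, with $1\le c\le n$ for some $n$. Multiply it by $\prod_i\prod_{c=1}^np(\lambda_i+cz)$. By (4.3) for $\beta=(-c,\dots,-c)$, the product is regular at the point $\lambda_1=\dots=\lambda_r=-cz$. So none of these hyperplanes is a pole of the product.

Next we identify $HG$. The push-forward along $G/P_\beta$ is the Weyl sum with denominator $e(\mathfrak g^{<0})$, and
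$$[\mathfrak g]_\beta=(-1)^{(r-1)(\beta_1+\dots+\beta_r)}\,\sigma_\beta(\mathsf v)/\mathsf v.$$
Put $S=(-1)^{r-1}q$. By (4.3), a Weyl orbit contributes to $HG$ the value at $\lambda=-\rho$ of the symmetric series
$$h=\mathsf v^{-1}\sum_{\beta\ \text{in the orbit}}S^{\beta_1+\dots+\beta_r}\,\mathcal S^{-\beta}(\mathsf vf).$$
Modulo the $p(\lambda_i)$ we have $\mathsf vh=\mathsf v\,h(-\rho)$. This is because $\prod(y-\lambda_i)$ acts on the top exterior power of $H[\lambda]/(p)$ by $\det(y-\lambda)=p(y)$. Summing over the orbits and using Lemma 4.1, we get
$$HG(t)=e^{\epsilon S/z}\,\Phi(f).\tag{4.4}$$

Finally we show that $\Phi(f)$ lies on the cone. By (C3), $f$ lies on the cone twisted by the inverse Euler class of $N$; the trivial summand $R$ has no effect. Put $\lambda_i=a_i+u_i$, and write
$$(\lambda_i+w)^{-1}=a_i^{-1}\big(1+(u_i+w)/a_i\big)^{-1}.$$
Since $\prod a_i=q$, the constant factors replace $Q^d$, for a curve in $B$, by $Q^dq^{-\langle c_1,d\rangle}$. This is its degree as a curve in the quotient $B$, because $\sum\lambda_i$ descends to $-c_1$.

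For the remaining factors, the inverse of the operator in (C2) is the product of the $r$ series $\Gamma_1$, up to a scalar factor allowed in (C1). The factor $\mathsf v/\mathsf v(a)=1+O(\delta)$ is also allowed. So are the operators $\exp(yz\partial_{x_i}^2)$ with $y$ formal. The result is polynomial in $y$ to each order in $\delta$, so we may put $y=1/2r$ and then $x=0$. All this converges $\delta$-adically, because the poles in $\delta$ are bounded in each degree of $(Q,t)$. By Lemma 4.1, $\Phi(f)$ satisfies the cone equation of $B$.

The constant term of $\Phi(f)$ in $(Q,t)$ is $z$. So in each degree the cone equation is a finite identity among Laurent polynomials in $q$. It therefore also holds over $\Lambda_L$. Now apply (C1) to (4.4). $\square$

For projective $W$, $r=1$, $R=0$ and $K=1$, this is the fixed divisor theorem of [16]. For $W=N$, compare [6].

## 5. Linking of Models

**Lemma 5.1.** *Let $G\subset G'$, and suppose that the action on $R$ extends to $G'$. Then $W'=G'\times_GW$ is a model for $G'$, with the same $Y$ and the same series $HG$.*

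Proof: Since $G'/G$ is affine, $W'$ is a $G'$-manifold, and its complete curves lie in the fibers of $W'\to G'/G$. So $W$ and $W'$ have the same equivariant cohomology, line bundles, invariant sections and series $F$.

Let $\gamma$ be a cocharacter of $G'$. It fixes $gG$ exactly when $g^{-1}\gamma g$ lies in $G$. Comparing tangent spaces, the components of $(G'/G)^\gamma$ are $Z'_\gamma$-orbits, and their attracting sets are $P'_\gamma$-orbits. These sets are closed and disjoint, since $G'/G$ is affine. They correspond to the conjugacy classes $\beta$ in $G$ which become conjugate to $\gamma$.

Consider one of them, and conjugate so that $\gamma=\beta$. The part of $(W')^+_\beta$ above it is $P'_\beta\times_{P_\beta}W^+_\beta$. It has the same equivariant homology as $W_\beta^+$. We claim that on this part
$$m'_\beta=m_\beta/\{\mathfrak g'/\mathfrak g\}_\beta.$$
Restrict both sides to a fixed component $Z'_\beta\times_{Z_\beta}C$. By the shift identity, the left side gives $m_\beta|_C/[\mathfrak g'/\mathfrak g]_\beta$. The right side gives the same, since the normal space of $P_\beta'/P_\beta$ in $G'/G$ is $(\mathfrak g'/\mathfrak g)^{<0}$. The claim follows from Lemma 3.1.

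Thus $\{\mathfrak g'\}_\beta m'_\beta=\{\mathfrak g\}_\beta m_\beta$. The maps $0^!$ and $\pi_\beta$ are the same for both models. $\square$

**Lemma 5.2.** *Let $W_1$ be an equivariant resolution of the closure in Lemma 2.2(b). It is a model on which $s$ is proper. If the mirror principle holds for $W_1$, it holds for $W$.*

Proof: The first assertion follows from Lemma 2.2. Extend the input to $W_1$. The divisor $D$ at infinity is nef and invariant, with complement $W$. Consider a point of $M_\beta(W_1)$ over $U$. Its principal component is not contained in $D$. So $\langle D,d\rangle\ge0$, with equality exactly when the point belongs to $M_\beta(W)$.

Hence the series of $W$ is obtained from that of $W_1$ by setting $Q^d=0$ whenever $\langle D,d\rangle>0$. Curves in $Y$ have $\langle D,d\rangle=0$, so this preserves the cone equation. $\square$

**Lemma 5.3.** *Let $W_1$ be a model, and let $W_2$ be its blow-up along a smooth invariant subvariety $\Sigma$ disjoint from $U$. The mirror principle holds for $W_1$ if and only if it holds for $W_2$.*

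Proof: Let $\hat W$ be the blow-up of $W_1\times\mathbb P^1$ along $\Sigma\times0$, with the action of $G\times\mathbb C^*$. It contains $W_1\times\infty$ and the proper transform $W_2$ of $W_1\times0$. Each $W_i$ is a $\mathbb C^*$-fixed divisor. Its normal bundle $\nu_i$ has weight $\pm1$ and is an invariant neighborhood of it.

Let $\kappa_i$ denote restriction to $\nu_i\setminus W_i$, followed by descent to $W_i$. On cohomology, this is restriction to $W_i$ followed by setting $u:=c_1(\nu_i)$ equal to zero. It is surjective on pure classes and on line bundles. So the degrees of $W_i$ inject into those of $\hat W$.

Take $L\boxtimes\mathcal O(1)$ minus a small multiple of the exceptional divisor, and twist it by a rational character of $\mathbb C^*$. As in [22], two choices of the character give ample classes $\hat L_i$ with $\mathbb C^*$-semistable loci $\nu_i\setminus W_i$. They descend to $L$ and to $L-\eta E$, with $\eta>0$ small. Both of these have semistable locus $U$.

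Let $\theta$ be an input on $\hat W$. Apply Proposition 4.2 to the group $\mathbb C^*$, with $K=G$, $R=0$ and $B=W_i$. We get
$$\sum_k\kappa_i\,\hat m_{(0,k)}(\theta)=F_{W_i}(t_i(\theta))\tag{5.1}$$
for an input $t_i(\theta)$ over $\Lambda_{\hat L_i}[[\theta]]$. Its term of degree zero is $\kappa_i\theta$. We claim that, for every cocharacter $\beta$ of $G$,
$$\sum_k\kappa_i\,\hat m_{(\beta,k)}(\theta)=m_\beta(t_i(\theta)).\tag{5.2}$$

Since $\mathbb C^*$ acts trivially on $R_0$, both sides are classes on $(W_i)^+_\beta$. By Lemma 3.1 it suffices to compare them on a component $C$ of $W_i^\beta$. Let $l$ be the weight of $\beta$ on $\nu_i|_C$. Write $(\beta,k)=(\beta,-l)+(0,k+l)$, and use the shift identity for $A=\beta(\mathbb C^*)\times\mathbb C^*$. This gives
$$\hat m_{(\beta,k)}|_C=Q^{d(C,(\beta,-l))}\,\frac{\sigma_{(\beta,-l)}\big(\hat m_{(0,k+l)}|_C\big)}{[N_{C/W_i}]_\beta}.$$
The cocharacter $(\beta,-l)$ acts trivially on $\nu_i|_C$. So $d(C,(\beta,-l))$ is the degree $d(C,\beta)$ of $W_i$. For the same reason, $\sigma_{(\beta,-l)}$ fixes $u$ and induces $\sigma_\beta$ modulo $u$. The functions $\hat m_{(0,j)}|_C$ are regular along $u=0$. Put $u=0$ and sum over $k$. By (5.1) and the shift identity for $W_i$, we obtain (5.2).

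The part of $\nu_i\setminus W_i$ over $U$ is $U\times\mathbb C^*$, for both values of $i$. So on $U$ the left side of (5.2) is independent of $i$. Therefore
$$HG_{W_1}(t_1(\theta))=HG_{W_2}(t_2(\theta)).\tag{5.3}$$
In each degree, the cone equation for this series is the same finite identity over $\Lambda_{\hat L_1}$ as over $\Lambda_{\hat L_2}$.

Suppose that the principle holds for one of the two models. Then (5.3) lies on $\mathcal L_Y$ for all $\theta$. Let $t$ be an input for the other model $W_i$. Since $\kappa_i$ is surjective, we can solve $t_i(\theta)=t$ over $\Lambda_{\hat L_i}[[t]]$, by induction on the degree. Substituting this solution shows that $HG_{W_i}(t)\in\mathcal L_Y$. $\square$

## 6. The Mirror Theorem

We recall equivariant weak factorization [1, Theorem 0.3.1][2]. Let $W'\to W$ be an equivariant projective birational morphism of $G$-manifolds, which is an isomorphism over an invariant open set $U$. Then it factors into equivariant blow-ups and blow-downs with smooth centers disjoint from $U$. Every intermediate manifold is projective over $W$.

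**Theorem 6.1.** *The mirror principle holds for every model: $HG(t)$ lies on the cone of $Y$ for every input $t$.*

Proof: Choose a faithful representation $R'$. By Lemma 5.1 we may assume that $G=GL(R)\times GL(R')$. By Lemma 5.2 we may assume that $s$ is proper.

Now $U$ is the frame bundle of two vector bundles $V,V'$ on $X$. Let $W_0$ be a standard model with the same $U$ and the same $s|_U$. The principle holds for $W_0$, by Proposition 4.2 applied to each component of $Y$.

Let $W'$ be an equivariant resolution of the closure of $U$ in $W\times_RW_0$. Its maps to $W$ and $W_0$ are projective, and are isomorphisms over $U$. Factor them both. A projective birational morphism onto a smooth variety is the blow-up of an ideal supported where it is not an isomorphism. The ideal is the direct image of an exceptional divisor, so it is invariant. By Lemma 2.2(a), all the intermediate manifolds are models. Lemma 5.3 carries the principle from $W_0$ to $W'$, and then to $W$. $\square$

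## 7. Applications

### 7.1. The reduction conjecture

Take $R=0$, so that $Y=X$. Every class on $X$ comes from a pure class on $W$. Hence $HG(t)$ runs through the whole cone of $X$. Thus the equivariant genus zero invariants of $W$ determine all those of $X$.

**Corollary 7.1.** *The reduction conjecture [16, Conjecture 1.8] holds, with curve classes taken modulo torsion.*

Proof: Here $W$ is projective and $G$ is a torus. For $A=G$, the right side of (3.1) is the formula defining the shift operators in [16]. So $HG(t)$ is the discrete Fourier transform of the equivariant $J$-function. Lemma 3.3, applied to every $L$ in the chamber, gives the conjectured support. Theorem 6.1 gives the rest. $\square$

### 7.2. Multiplicative classes

We keep $R=0$. Let $\mathcal V$ be an integer combination of bundles $R_j\otimes L_j$ on $W$, where the $R_j$ are representations and the $L_j$ are equivariant line bundles. Let $V$ be its descent to $X$. By Lemma 2.3, every difference of vector bundles on $X$ arises in this way.

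The Chern roots of $\mathcal V$ are $\rho=\chi+c_1(L_j)$, where $\chi$ is a weight of $R_j$. Let $n_\rho\in\mathbb Z$ be their multiplicities. Put $k_\rho=\chi(\beta)+\langle L_j,d\rangle$, and write $m_\beta=\sum m_{\beta,d}Q^d$.

**Theorem 7.2.** *For $b$ as in (C2), the series*
$$HG^b(t)=\sum_{\beta,d}Q^d\,\pi_{\beta*}\left(\{\mathfrak g\}_\beta\,m_{\beta,d}(t)\prod_\rho\left(\frac{\prod_{c\le k_\rho}b(\rho+cz)}{\prod_{c\le0}b(\rho+cz)}\right)^{n_\rho}\right)$$
*lies on the cone of $X$ twisted by $(V,b)$.*

Proof: By (C1), there is an input $t'$ with
$$F_W(t')=\prod_\rho\Delta(\rho+z\partial_{L_j})^{-n_\rho}F_W(t).$$
The shift identity and Lemma 3.1 give
$$m_{\beta,d}(t')=\prod_\rho\Delta(\rho+k_\rho z)^{-n_\rho}\,m_{\beta,d}(t).$$
Since $\Delta(w-z)=b(w)\Delta(w)$, it follows that $HG^b(t)=\prod\Delta(\rho)^{n_\rho}HG(t')$. Now use Theorem 6.1 and (C2). $\square$

Multiplying $b$ by a constant only rescales $Q$. So we may take $b(w)=x+w$, the Chern polynomial.

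**Corollary 7.3.** *Let $b$ be the Chern polynomial. Suppose that $n_\rho k_\rho\ge0$ and $\langle c_1(W)-c_1(\mathcal V),d\rangle\ge0$ whenever $m_{\beta,d}(0)|_U\neq0$. Then $HG^b(0)=zI_0+I_1+O(z^{-1})$, where $I_0$ is a scalar and $\tau=I_1/I_0$ lies in $H^0(X)\oplus H^2(X)$. For every divisor class $D$,*
$$\sum_d\langle D,d\rangle K_d\,Q^de^{\langle\tau,d\rangle}=\mathop{\rm Res}_{z=0}\int_XD\;b(V)\,e^{-\tau/z}\,\frac{HG^b(0)}{I_0}.$$

Proof: The coefficient of $Q^d$ is polynomial in $x$. By (3.1) it is homogeneous of complex degree $1-\langle c_1(W)-c_1(\mathcal V),d\rangle\le1$. This gives the expansion. By the dilaton equation, $HG^b(0)/I_0$ is the point of the twisted cone with input $\tau$. The string and divisor equations give the formula. $\square$

Take $G=1$ and $\mathcal V=\sum L_i^+-\sum L_j^-$. If $X$ is an admissible balloon manifold, then $m_{0,d}(0)=z/e(X_0/W_d)$ by [21, Lemma 3.2], with $\alpha=-z$. Corollary 7.3 is then the mirror formula of [21].

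### 7.3. Divisors which are not nef

Let $i:D\to X$ be any smooth divisor. We use coefficient rings in which each monomial has an integer *charge*. For a curve in $X$, the charge of $Q^d$ is $\langle D,d\rangle$. Let $f$ be a series on $X$ and $g$ a series on $D$. We call $(f,g)$ a *Lefschetz pair* if their parts of charge $k$ satisfy
$$g_k=[D]_k\,i^*f_k\quad(k\ge0),\qquad\quad f_k=\prod_{k<c<0}(D+cz)\;i_*g_k\quad(k<0).\tag{7.1}$$
We call $f_k$ for $k\ge0$, and $g_k$ for $k<0$, the *free parts*.

**Theorem 7.4.** *Prescribe the polynomial parts of the free parts arbitrarily, with constant term $z$. Then there is a unique Lefschetz pair having these polynomial parts with $f\in\mathcal L_X$ and $g\in\mathcal L_D$.*

Proof: We may take the prescribed data to be $z+\sum_k\tau_k$. Here $\tau_k$ is the general element of $H^*(X)[z]$ for $k\ge0$, and of $H^*(D)[z]$ for $k<0$. Its coordinates are variables of charge $k$.

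The cone equations for the free parts determine a unique Lefschetz pair, recursively. Let $\mathcal E=\sum\mathcal E_d(\tau)Q^d$ be the error in the other cone equations. It vanishes on the data of every Lefschetz pair which lies on the two cones. We produce enough such pairs to force $\mathcal E=0$.

Let $W$ be the blow-up of $X\times\mathbb C$ along $D\times0$. Let $G=\mathbb C^*$ scale $\mathbb C$, with weight $\lambda$. Let $E_1,E_2$ be the proper transforms of $X\times0$ and $D\times\mathbb C$. Take $L$ to be $E_1+E_2$ plus a sufficiently ample class from $X$. Then $U=W\setminus(E_1\cup E_2)$ and $U/G=X$.

Theorem 6.1 with $R=0$ gives a point $f\in\mathcal L_X$. With $s$ the projection to $\mathbb C$, it gives a point $g\in\mathcal L_D$. Record the degree of a section by $Q^dy_1^{k_1}y_2^{k_2}$, where $d$ is its image in $X$, which is effective, and $k_j$ is its degree on $E_j$. Since $\lambda=D+E_1-E_2$, we have $\beta=\langle D,d\rangle+k_1-k_2$. Take this number as the charge. By (3.2), $(f,g)$ is a Lefschetz pair. Let $\tau(t)$ be its data.

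We compute $\tau(t)$ at $Q=0$. The fixed locus consists of $E_1\cong X$, with normal class $\lambda-D$, and of $E_2\cap s^{-1}(0)\cong D$, with normal classes $\lambda$ and $D-\lambda$. The irreducible curves contracted in $X$ have degree $y_1y_2$. Let $F^0=z+t+O(t^2)$ be the degree zero part of $F_W(t)$. For $k\ge1$ put
$$\tau^0_k=\left(\frac{F^0|_{X,\ \lambda=D+kz}}{k!\,z^k}\right)_+,\qquad\tau^0_{-k}=\left(\frac{F^0|_{D,\ \lambda=D-kz}}{k!\,z^k}\right)_+,$$
and put $\tau^0_0=t|_{X,\lambda=D}$. At $Q=0$ the shift identity gives, for $k\ge0$,
$$\tau_k=y_1^k\big(\tau_k^0+O(y_1y_2)\big),\qquad\tau_{-k}=y_2^k\big(\tau^0_{-k}+O(y_1y_2)\big).\tag{7.2}$$

For each $n$, the linear part of $t\mapsto(\tau^0_k)_{|k|\le n}$ is surjective. Indeed, let $j\ge1$, $a\in H^*(X)[z]$ and $\gamma\in H^*(D)[z]$, and let $\iota$ be the inclusion of $E_2=D\times\mathbb C$. To first order:

- $t=a$ gives $\tau_0^0=a$;
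- $t=a\prod_{c=0}^{j-1}(E_1-cz)$ gives $\tau^0_j=a$, and $\tau_k^0=0$ for $k<j$;
- $t=\iota_*\gamma\prod_{c=1}^{j-1}(E_2-cz)$ gives $\tau^0_{-j}=\gamma$, and $\tau_k^0=0$ for $k>-j$.

Suppose that $\mathcal E\ne0$, and choose $d$ of least degree with $\mathcal E_d\ne0$. Then $\mathcal E_d$ vanishes on (7.2). Give $\tau_k$ the order $|k|$, and let $\mathcal E'\neq0$ be the part of $\mathcal E_d$ of lowest order $n$. It is polynomial in the $\tau_k$ with $0<|k|\le n$, and a power series in $\tau_0$. Taking the terms of degree $n$ in $(y_1,y_2)$, we get $\mathcal E'(\tau^0(t))=0$. So the lowest homogeneous term of $\mathcal E'$ at $\tau^0(0)$ vanishes on the image of a surjective linear map. This is a contradiction. $\square$

By uniqueness, we also have the following. If a Lefschetz pair satisfies both cone equations in lower degrees, then in degree $d$ the equation for the free part implies the other one.

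**Corollary 7.5.** *Let $D_1,\dots,D_r$ be smooth divisors with normal crossings, and let $i:Y\to X$ be their intersection. Suppose that $\langle c_1(X),d\rangle>0$ for every effective $d$ which is negative on some $D_j$. This holds, for instance, if $X$ is Fano. Write $F_X(0)=\sum J_dQ^d$. Then there is a point $g\in\mathcal L_Y$ with*
$$i_*g=\sum_dJ_dQ^d\prod_{j=1}^r\frac{\prod_{c\le\langle D_j,d\rangle}(D_j+cz)}{\prod_{c<0}(D_j+cz)}.$$
*For $r=1$, $g$ is the point whose polynomial part is that of $\sum_{\langle D_1,d\rangle\ge0}Q^d[D_1]_{\langle D_1,d\rangle}\,i^*J_d$.*

Proof: For $A\subset\{1,\dots,r\}$, put $Y_A=\bigcap_{j\in A}D_j$. Let $I=I(d)$ be the set of $j$ with $\langle D_j,d\rangle<0$. Given classes $n_d$ on $Y_{I(d)}$, define a series $f^A$ on each $Y_A$ as follows. Restrict $n_d$ to $Y_{I\cup A}$ and push it forward to $Y_A$. Then multiply by the first factor in (7.1) for each $j\in A\setminus I$, and by the second for each $j\in I\setminus A$. By transversality, every $(f^A,f^{A\cup\{j\}})$ is a Lefschetz pair.

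Put $n_0=z$. Inductively choose $n_d$, with no polynomial part, so that $f^{I(d)}$ satisfies its cone equation in degree $d$. Any $A$ is reached from $I(d)$ by adding indices outside $I(d)$ and removing indices inside it. By the observation above, each such step preserves the cone equation in degree $d$. So every $f^A$ lies on its cone.

The class $f^\emptyset_d$ is homogeneous of degree $1-\langle c_1(X),d\rangle$. If $I(d)\ne\emptyset$, this degree is at most zero and the class has no component in $H^0(X)$. So it has no polynomial part. Hence $f^\emptyset=F_X(0)$, and we take $g=f^{\{1,\dots,r\}}$. $\square$

## 8. Concluding Remarks

The hypothesis on $c_1(X)$ in Corollary 7.5 cannot be dropped. Let $D$ be a smooth rational curve on a K3 surface. Then $F_X(0)=z$, and the conclusion would read $i_*F_{\mathbb P^1}(0)=zD$, which is false. Theorem 7.4 still applies to this pair: in negative degrees it is $D$ that determines the series of $X$. When $D$ is nef there are no negative degrees, and we recover the quantum Lefschetz theorem of [19][8].

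For a bundle which does not split, Theorem 6.1 expresses the answer through the equivariant invariants of $W$. We have not eliminated $W$ in that case. We have also not treated orbifold quotients, for which the standard model is itself an orbifold, nor curves of higher genus.

## References

[1] D. Abramovich, K. Karu, K. Matsuki and J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[2] D. Abramovich and M. Temkin, *Functorial factorization of birational maps for qe schemes in characteristic 0*, Algebra Number Theory 13 (2019).

[3] A. Bertram, I. Ciocan-Fontanine and B. Kim, *Gromov–Witten invariants for abelian and nonabelian quotients*, J. Algebraic Geom. 17 (2008).

[4] J. Brown, *Gromov–Witten invariants of toric fibrations*, Int. Math. Res. Not. (2014).

[5] I. Ciocan-Fontanine and B. Kim, *Wall-crossing in genus zero quasimap theory and mirror maps*, Algebr. Geom. 1 (2014).

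[6] I. Ciocan-Fontanine and Y. Koto, *A mirror theorem for partial flag bundles*, arXiv:2602.09602.

[7] T. Coates, A. Corti, H. Iritani and H.-H. Tseng, *Computing genus-zero twisted Gromov–Witten invariants*, Duke Math. J. 147 (2009).

[8] T. Coates and A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[9] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 44 (1974).

[10] H. Fan and Y.-P. Lee, *On Gromov–Witten theory of projective bundles*, Michigan Math. J. 69 (2020).

[11] A. Givental, *A mirror theorem for toric complete intersections*, alg-geom/9701016.

[12] E. González, *Quantum Kirwan and shift operators*, arXiv:2612.20245.

[13] T. Graber and R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[14] Z. Gu, S. Yu and T. Y. Yu, *Quantum cohomology of variations of GIT quotients and flips*, arXiv:2508.15770.

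[15] H. Iritani, *Shift operators and toric mirror theorem*, Geom. Topol. 21 (2017).

[16] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[17] H. Iritani and Y. Koto, *Quantum cohomology of projective bundles*, arXiv:2307.03696.

[18] Y. Koto, *A mirror theorem for non-split toric bundles*, arXiv:2310.09888.

[19] Y.-P. Lee, *Quantum Lefschetz hyperplane theorem*, Invent. Math. 145 (2001).

[20] B. Lian, K. Liu and S.-T. Yau, *Mirror Principle I*, Asian J. Math. 1 (1997).

[21] B. Lian, K. Liu and S.-T. Yau, *Mirror Principle II*, Asian J. Math. 3 (1999).

[22] M. Thaddeus, *Geometric invariant theory and flips*, J. Amer. Math. Soc. 9 (1996).

[23] J. Wang, *A mirror theorem for Gromov–Witten theory without convexity*, arXiv:1910.14440; *Quantum Lefschetz theorem revisited*, preprint, 2023.

[24] R. Webb, *Abelianization and quantum Lefschetz for orbifold quasimap I-functions*, preprint, 2021.

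[25] C. Woodward, *Quantum Kirwan morphism and Gromov–Witten invariants of quotients I, II, III*, Transform. Groups 20 (2015).

[26] F. You, *Relative mirror symmetry, theta functions and the Gamma conjecture*, arXiv:2508.06750; *Relative mirror symmetry for non-Fano varieties*, arXiv:2510.13027.

[27] Y. Zhou, *Quasimap wall-crossing for GIT quotients*, Invent. Math. 227 (2022).
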